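\documentclass[11pt]{amsart}
\usepackage{a4wide,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Cau}{\mathcal{C}}
\newcommand{\Dv}{\mathcal{D}}
\newcommand{\Good}{\mathcal{G}}
\newcommand{\Hb}{\mathcal{H}_\beta}
\newcommand{\Fluct}{\mathrm{Fluct}}
\newcommand{\Sine}{\mathrm{Sine}_\beta}
\newcommand{\indic}{\mathbf{1}}
\newcommand{\db}{\bar\partial}
\newcommand{\pv}{\mathrm{p.v.}\!}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
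\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Local Laws and a Sharp Mesoscopic CLT for $\beta$-ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the one-dimensional log-gas at any inverse temperature $\beta>0$, with a potential that is $C^{2,\gamma}$ near one point of the bulk. We determine the Sobolev regularity that a test function needs for the CLT at mesoscopic scales. It is $H^{1/2}$ for $\beta<4$, a logarithm more for $\beta=4$, and $H^{1-2/\beta}$ for $\beta>4$. None of these conditions can be weakened. On the way we show that the gas is close in total variation to the $\Sine$ process on any window holding $o(N)$ particles. The main tool is total positivity, which also gives sub-Gaussian concentration at every scale for an arbitrary potential.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{General Set-Up}
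Fix $\beta>0$. Given a measurable function $w\geq0$, the \textit{log-gas with weight} $w$ is the probability measure on $\{x_1<\dots<x_N\}$ with density proportional to
\begin{equation*}
\prod_{i<j}(x_j-x_i)^\beta\prod_i w(x_i),
\end{equation*}
whenever this can be normalized. The \textit{$\beta$-ensemble} $\P_N$ with potential $V$ is the case $w=e^{-\beta NV}$. Under mild conditions its empirical measure $\mu_N=\frac1N\sum_i\delta_{x_i}$ converges to an equilibrium measure $\mu_V$.

\subsection{Multiscale Analysis}
A scale $L=L(N)$ is \textit{mesoscopic} if $L\to0$ and $NL\to\infty$. Peilen \cite[Theorem 3]{P24} proved a CLT for $\sum_i\theta((x_i-a)/L)$ at every such scale, for $a$ in the bulk, $\theta\in C_c^{13}$, and a noncritical potential that is smooth on the whole line. The limiting variance is $\frac2\beta\|\theta\|^2_{H^{1/2}}$, where
\begin{equation*}
\|\theta\|_{H^{1/2}}^2=\frac1{4\pi^2}\int|k||\hat\theta(k)|^2\,dk,\qquad \hat\theta(k)=\int\theta(x)e^{-ikx}\,dx.
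\end{equation*}
The question whether a finite limiting variance suffices for the CLT goes back to Johansson \cite{J98}. We show that in the bulk it does if and only if $\beta<4$, and we find the correct condition for all other $\beta$.

\subsection{Statement of Assumptions}
We translate the point under study to the origin, and assume the following.
\begin{enumerate}
\item[A1] (law of large numbers): $\P_N$ is defined for large $N$, and $\mu_N$ converges weakly in probability to a deterministic probability measure $\mu_V$.
\item[A2] (local regularity): on some neighborhood of $0$, $V$ is $C^{2,\gamma}$ for some $\gamma\in(0,1)$, and $\mu_V\geq c\,dx$ for some $c>0$.
\end{enumerate}
A1 holds, for instance, if $V$ is continuous and $V(x)/\log|x|\to\infty$ \cite[Theorem 2.6.1]{AGZ10}. Both assumptions hold at every bulk point in the setting of \cite{P24}. Nothing is assumed about the number of cuts, the edges, or criticality.

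In this generality we center linear statistics with a deterministic density $\rho_N$ that converges to that of $\mu_V$. One can center with $\mu_V$ itself under the following macroscopic condition.
\begin{enumerate}
\item[T] (tightness): $\mu_V$ has compact support, and $\sum_if(x_i)-N\int f\,d\mu_V$ is tight for every $f\in C_c^\infty(\R)$.
\end{enumerate}
We do not prove T, and use it only to change the centering. It is known for smooth one-cut regular potentials \cite{BLS18} and analytic multi-cut regular potentials \cite{Sh13,BG24}. In the setting of \cite{P24} it is the macroscopic case of Theorem 2 there.

\subsection{Statement of Results}
The first result needs neither A1 nor A2.

\begin{theo}[Concentration]\label{T1}
There is an absolute constant $C$ with the following property. Let $\im z>0$, and let $f:\R\to\R$ be Lipschitz with $|f'(x)|\leq \im z/|x-z|^2$ and $f(+\infty)=f(-\infty)$. For every $N$, $\beta$ and weight $w$, the statistic $F=\sum_if(x_i)$ satisfies
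\begin{equation*}
\log\E\exp\big(s(F-\E F)\big)\leq C(1+\beta^{-1})s^2,\qquad s\in\R.
\end{equation*}
\end{theo}

From now on A1 and A2 are in force, $N$ is large, and constants may depend on $\beta$ and $V$.

\begin{theo}[Local Law]\label{T2}
There are $\delta>0$ and deterministic functions $\rho_N\geq c>0$ on $[-\delta,\delta]$, bounded in $C^{1,\gamma}$ and converging uniformly to the density $\rho$ of $\mu_V$, such that the following holds for
\begin{equation*}
\Fluct_N(\xi):=\sum_i\xi(x_i)-N\int\xi\rho_N\,dx.
\end{equation*}
If $\theta\in C^2$ is real and supported in $[-1,1]$, $L>0$, $|a|+L\leq\delta$ and $\xi=\theta((\cdot-a)/L)$, then
\begin{equation*}
\big|\log\E\exp(s\Fluct_N(\xi))\big|\leq C\big(|s|\|\theta\|_{C^2}+s^2\|\theta\|_{C^1}^2\big),\qquad s\in\R.
\end{equation*}
If T holds, then $|\rho_N-\rho|\leq C/N$ on $[-\delta,\delta]$.
\end{theo}

In contrast with \cite[Theorem 2]{P24}, there is no good event, cubic term or minimal scale.

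Let $T_N(x)=N\int_0^x\rho_N$, and let $\Xi_N=\{T_N(x_i):|x_i|\leq\delta\}$ be the \textit{unfolded configuration}. We write $\Sine$ for the bulk limit of the Gaussian $\beta$-ensemble \cite{VV09}, scaled to have intensity one. Two sequences of laws are \textit{mutually contiguous} if a sequence of events has probability tending to $0$ under one exactly when it does under the other.

\begin{theo}[Universality in Total Variation]\label{T3}
There are $c,C>0$ such that for $1\leq\ell\leq cN$,
\begin{equation*}
d_{TV}\big(\Xi_N\cap[-\ell,\ell],\ \Sine\cap[-\ell,\ell]\big)\leq\frac{C}{\sqrt{\log(N/\ell)}}.
\end{equation*}
For $\ell=cN$ the two sequences of laws are mutually contiguous.
\end{theo}

To state the main result, set
\begin{equation*}
A_\beta(t)=1+\int_0^t(1+x)^{-4/\beta}dx,\qquad\omega_\beta(k)=|k|A_\beta(|k|),\qquad \|\theta\|_{\Hb}^2=\int(1+\omega_\beta)|\hat\theta|^2\,dk.
\end{equation*}
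Thus $\Hb=H^{1/2}$ for $\beta<4$ and $\Hb=H^{1-2/\beta}$ for $\beta>4$, while $\omega_4(k)\sim|k|\log|k|$.

\begin{theo}[Central Limit Theorem]\label{T4}\leavevmode
\begin{enumerate}
\item[(i)] For every real, compactly supported $\theta\in\Hb$ and every mesoscopic scale $L$,
\begin{equation*}
\Fluct_N\big(\theta(\cdot/L)\big)\implies\mathcal N\Big(0,\frac2\beta\|\theta\|^2_{H^{1/2}}\Big).
\end{equation*}
Under T, the same holds with $\rho$ in place of $\rho_N$.
\item[(ii)] Let $\omega\geq0$ be even, measurable and locally bounded, with $\omega=o(\omega_\beta)$ at infinity. Let $L$ be mesoscopic or a small constant. Then there is a real continuous $\theta$, supported in $[-1,1]$ and with $\int\omega|\hat\theta|^2<\infty$, such that $\sum_i\theta(x_i/L)-c_N$ is not tight for any choice of constants $c_N$.
\end{enumerate}
\end{theo}

In particular, the CLT holds for all $\beta$ as soon as $\theta\in H^1$. The same space governs the macroscopic scale.

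\begin{coro}\label{macro}
Suppose that $\mu_V$ has compact support and that A2 holds at each point of an open set $\mathcal O$. If $\sum_if(x_i)-N\int f\,d\mu_V$ has a Gaussian limit for every real $f\in C_c^\infty(\R)$, then it has one for every real $f\in\Hb$ with compact support in $\mathcal O$.
\end{coro}

We do not treat the edges or give a rate in Theorem \ref{T4}, and we do not expect the rate in Theorem \ref{T3} to be optimal.

\subsection{Relation to Other Work}
Before \cite{P24}, the mesoscopic CLT was proved at power scales in \cite{BL18}. For analytic one-cut potentials, \cite{BMP22} proved an optimal local law, and \cite{DLP26} proves optimal local laws and a mesoscopic CLT with $\beta$ depending on $N$. Proposition \ref{local} below gives a bulk estimate of the same order under A1 and A2 alone.

Rough test functions have been studied in special models. The bulk CLT for Wigner matrices holds in $H^{1/2+\epsilon}$ \cite{LS22}. Gorbunov \cite{G25} reaches $H^{1/2}$ for the circular ensemble and $\Sine$ when $\beta\leq2$. Lambert \cite{Lam21} observed that $H^{1/2}$ does not control the variance for the circular ensemble at $\beta=4$.

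The threshold in Theorem \ref{T4} reflects the term $x^{-4/\beta}\cos2\pi x$ in the pair correlation of $\Sine$, predicted by Haldane and Forrester. Decay estimates for this correlation are in \cite{QV25}, and its leading asymptotics are in \cite{A26b}. Those papers analyze differential equations for the Fourier modes of a phase diffusion, as we do in the first half of Appendix \ref{app}. We claim no novelty for the exponent obtained there.

The preprint \cite[Theorem 1.1]{Z26} asserts a macroscopic variance bound and CLT for the Gaussian potential, for $H^{1/2+\epsilon}$ functions supported in the bulk and all $\beta>0$. For $\beta\leq4$, Corollary \ref{macro} needs less regularity, although it gives no variance bound. For $\beta>4$, that assertion is incompatible with Theorem \ref{T4}(ii). In the version we consulted, the covariance estimate of \cite{Z26} uses a relaxation rate of order $N$ for Dyson Brownian motion, whereas $\sum_ix_i$ relaxes at rate $1/2$ in that normalization.

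Bulk universality for local observables was proved in \cite{BEY14,Sh14,BFG15}, and recently by new methods in \cite{BH26,CL26}; see also \cite{A26a}. We know of no earlier total variation result on all windows of $o(N)$ particles, nor of an earlier form of Theorem \ref{T1} for general $\beta$.

\subsection{Outline of the Proof}
The ordered particles satisfy the FKG inequality. In \S\ref{basic} we show that this survives on the circle after the center of mass is confined by a Gaussian factor, which gives Theorem \ref{T1}. The local law then reduces to computing a mean. This is done in \S\ref{uniform} with the loop equation of \cite{J98}.

In \S\ref{comparison} we make the density locally constant by a change of variables in the manner of \cite{Sh14,BLS18}. We then freeze the particles outside a block and interpolate between two boundary conditions, an idea from \cite{EY15}. By FKG, the effect of moving the boundary is dominated by that of an explicit barrier. Near the observation window the barrier acts like a translation, which is cheap by the logarithmic cutoff familiar from Mermin--Wagner arguments.

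In \S\ref{clt} we deduce Theorem \ref{T4} from Theorem \ref{T3} and two estimates on $\Sine$, proved in Appendix \ref{app}.

Throughout, $f[x,y]=\frac{f(x)-f(y)}{x-y}$ and $f[x,x]=f'(x)$. The $L^p$ norm of a random variable is $\|\cdot\|_p$. We write $\eta=\im z$ and $\DD_r=\{|z|<r\}$.

\section{Basic Results}\label{basic}

\subsection{Total Positivity}
Give $\R^n$ the coordinatewise order. For probability densities $p,q$, consider the condition
\begin{equation}\label{holley}
p(x\wedge x')\,q(x\vee x')\geq p(x)\,q(x')\qquad\text{for all }x,x'.
\end{equation}
A density $p$ is called $\mathrm{MTP}_2$ if this holds with $q=p$. We use the following classical facts \cite{KR80}.
\begin{itemize}
\item (Holley) Under \eqref{holley}, $\E_pF\leq\E_qF$ for every increasing $F$.
\item (FKG) Under an $\mathrm{MTP}_2$ density, increasing functions have nonnegative covariance.
\item Under an $\mathrm{MTP}_2$ density, the conditional expectation of an increasing function given some of the coordinates is increasing in those coordinates.
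\end{itemize}
Monotonicity is only required on the set where the density is positive. A product of one-variable factors and of log-concave functions of the differences $x_j-x_i$ is $\mathrm{MTP}_2$. Since $t_+^\beta$ is log-concave, this includes every log-gas.

\begin{lem}\label{order}
Let $u$ be a subvector of a vector with $\mathrm{MTP}_2$ density. Let $S,\bar S$ be integrable, with $\bar S+S$ and $\bar S-S$ increasing. Set $\Phi=\E[S|u]-\E S$ and $\bar\Phi=\E[\bar S|u]-\E\bar S$. Then for all $\lambda\geq0$,
\begin{equation*}
\E(|\Phi|-\lambda)_+\leq\E(2|\bar\Phi|-\lambda)_+.
\end{equation*}
\end{lem}
\begin{proof}
The functions $\Phi_\pm=\bar\Phi\pm\Phi$ are increasing and centered. The function $\varphi(t)=(|t|-\lambda)_+$ is even and convex, and its right derivative $\varphi'$ is bounded and increasing. By convexity and FKG,
\begin{equation*}
\E\varphi(2\bar\Phi)\geq\E\varphi(\Phi_\pm)+\E[\varphi'(\Phi_\pm)\Phi_\mp]\geq\E\varphi(\Phi_\pm).
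\end{equation*}
Since $\Phi=\frac12(\Phi_+-\Phi_-)$, convexity finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
The second derivative of $\log\E e^{sF}$ is the variance of $F$ for the weight $we^{sf}$. It therefore suffices to prove $\Var F\leq C(1+\beta^{-1})$ for every weight.

Substitute $x=\re z+\eta\tan(\vartheta/2)$. Then $f$ becomes a $2\pi$-periodic, $1$-Lipschitz function of $\vartheta$. The law of the angles on $\{-\pi<\vartheta_1<\dots<\vartheta_N<\pi\}$ has density proportional to
\begin{equation*}
p(\vartheta)=\prod_{i<j}k(\vartheta_j-\vartheta_i)\prod_i\tilde w(\vartheta_i),\qquad k(t)=\sin^\beta(t/2)\indic_{0<t<2\pi},
\end{equation*}
for some $2\pi$-periodic $\tilde w$. Regard $p$ as a function on $\{\vartheta_1<\dots<\vartheta_N<\vartheta_1+2\pi\}$. The shift
\begin{equation*}
\vartheta\mapsto(\vartheta_2,\dots,\vartheta_N,\vartheta_1+2\pi)
\end{equation*}
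preserves this set, $p$, $F$ and Lebesgue measure. It increases $\Sigma=\sum_i\vartheta_i$ by $2\pi$, and the original simplex is a fundamental domain for it up to a null set.

Let $\lambda=\min(\beta/4,1)$, and let $\mathbb Q$ have density proportional to $p\,e^{-\lambda\Sigma^2/2}$ on the larger set. Uniformly in $t\in\R$,
\begin{equation*}
\sum_{n\in\mathbb Z}e^{-\lambda(t+2\pi n)^2/2}\asymp\lambda^{-1/2},\qquad\sum_{n\in\mathbb Z}(t+2\pi n)^2e^{-\lambda(t+2\pi n)^2/2}\lesssim\lambda^{-3/2},
\end{equation*}
with absolute constants. Hence $\E_{\mathbb Q}\Sigma^2\lesssim1/\lambda$. Moreover, the projection of $\mathbb Q$ to the fundamental domain has density bounded above and below with respect to the original law, so $\Var F\lesssim\Var_{\mathbb Q}F$.

We have $\Sigma^2=N\sum_i\vartheta_i^2-\sum_{i<j}(\vartheta_j-\vartheta_i)^2$, so the pair factor of $\mathbb Q$ is $k(t)e^{\lambda t^2/2}$. Its logarithm has second derivative $\lambda-\beta/(4\sin^2(t/2))\leq0$. Thus $\mathbb Q$ is $\mathrm{MTP}_2$. Both $\Sigma+F$ and $\Sigma-F$ are increasing, and FKG gives $\Var_{\mathbb Q}F\leq\Var_{\mathbb Q}\Sigma\lesssim1/\lambda$. \qed

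\subsection{Extensions to the Plane}
We use pseudo-analytic extensions \cite{D93}. Let $g\in C^{k,\gamma'}$ be real and supported in $[-1,1]$, with $k\geq1$ and $0<\gamma'\leq1$. Then $g$ has an extension $\tilde g\in C^1(\mathbb C)$, supported within distance $1/2$ of $[-1,1]$, with
\begin{equation}\label{ext}
\tilde g(\bar z)=\overline{\tilde g(z)},\qquad|\tilde g|\lesssim\|g\|_{\infty},\qquad|\db\tilde g(z)|\lesssim\|g\|_{C^{k,\gamma'}}|\eta|^{k-1+\gamma'}.
\end{equation}
Indeed, take $\varphi\in C_c^\infty$ with $\varphi(-t)=\overline{\varphi(t)}$ and $\int t^j\varphi=i^j$ for $0\leq j\leq k$. Multiply $\int g(x+\eta t)\varphi(t)\,dt$ by an even cutoff in $\eta$, and apply Taylor's formula to $g'$. Other supports are handled by scaling.

Let $\Cau u(z)=\frac1\pi\int\frac{u(\zeta)}{z-\zeta}d^2\zeta$, so that $\db\Cau u=u$ and $\tilde g=\Cau\db\tilde g$. We need three standard facts, in which $u$ is supported in a fixed bounded set.
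\begin{enumerate}
\item[(C1)] If $|u|\leq|\eta|^{\gamma-1}\indic_{|\eta|\leq\epsilon}$, then $\Cau u$ is continuous and $|\Cau u|\lesssim\epsilon^{\gamma/2}$.
\item[(C2)] If $|u|\leq|\eta|^\gamma$, then $\Cau u\in W^{1,2}_{\mathrm{loc}}$ and $\|\Cau u\|_{C^{1,\gamma}(\R)}\lesssim1$.
\item[(C3)] If $H$ is holomorphic in $\DD_{2r}$ and $|H|\leq|\eta|^{-k}$, then $|H|\lesssim_{r,k}1$ in $\DD_r$.
\end{enumerate}
For (C1), integrate first in $\re\zeta$, which costs a logarithm. In (C2), the first claim is the $L^2$ boundedness of the Beurling transform. For the second, differentiate under the integral, and compare the derivatives at $x$ and $x'$ by splitting at $|\zeta-x|=2|x-x'|$. For (C3), apply the maximum principle to $(z^2-r_1^2)^kH(z)$ on $\DD_{r_1}$, with $r_1=3r/2$.

\section{Uniform Bound on Fluctuations}\label{uniform}

\begin{defi}
A function $f\in C^2(\R;\mathbb C)$ is \textit{adapted} to a nonreal $z$ if $|f^{(j)}(x)|\leq|\eta||x-z|^{-j-1}$ for $j=0,1,2$.
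\end{defi}

\begin{prop}\label{local}
There are $\delta>0$, functions $\rho_N$ on $[-2\delta,2\delta]$ with the lower bound, regularity and limit stated in Theorem \ref{T2}, and finite positive measures $m_N$ equal to $N\rho_N\,dx$ on that interval, with the following properties.
\begin{enumerate}
\item[(i)] Let $\nu=\sum_i\delta_{x_i}-m_N$. If $f$ is adapted to some $z\in\DD_1$, then $\|\nu(f)\|_p\lesssim\sqrt p$ for all $p\geq1$.
\item[(ii)] The function $e_N(x)=NV'(x)-\pv\int\frac{m_N(dy)}{x-y}$ is $O(1)$ on $[-\delta,\delta]$.
\end{enumerate}
\end{prop}

\subsection{The Loop Equation}
Let $\bar\mu_N=\E\mu_N$, $g_N(z)=\int\frac{\mu_N(dx)}{z-x}$ and $G_N=\E g_N$. Let $G_\infty$ be the corresponding transform of $\mu_V$. Take a smooth cutoff $\chi$, supported where A2 holds and equal to $1$ on $[-2\delta_0,2\delta_0]$. Let $W$ be the extension \eqref{ext} of $\chi V'$, so that $|\db W|\lesssim|\eta|^\gamma$.

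Put $c_\beta=\frac1\beta-\frac12$. For smooth $\psi$ supported in the support of $\chi$, integration by parts gives
\begin{equation*}
\E\Big[\frac12\iint\psi[x,y]\,d\mu_Nd\mu_N+\frac{c_\beta}N\int\psi'\,d\mu_N-\int V'\psi\,d\mu_N\Big]=0.
\end{equation*}
We take $\psi=\frac{\chi}{z-\cdot}=\frac1{z-\cdot}-k_z$, where $k_z=\frac{1-\chi}{z-\cdot}$. The function
\begin{equation*}
H_N(z)=\E\Big[\iint k_z[x,y]\,d\mu_Nd\mu_N+\frac{2c_\beta}N\int k_z'\,d\mu_N\Big]
\end{equation*}
is holomorphic in $\DD_{2\delta_0}$ and real on the real axis. It converges locally uniformly by A1. From $W=\Cau\db W$ we get $\int\frac{W(z)-W(x)}{z-x}\bar\mu_N(dx)=\Cau[G_N\db W](z)$. The loop equation therefore reads
\begin{equation}\label{loop}
(G_N-W)^2+2\Cau[G_N\db W]-H_N-W^2=\frac{2c_\beta}NG_N'-\E(g_N-G_N)^2.
\end{equation}
Since $|G_N|\leq1/|\eta|$, the Cauchy transform is bounded by (C1). Also $|G_N'|\leq|G_N|/|\eta|$, and Theorem \ref{T1} bounds the last term by $C(N\eta)^{-2}$. Hence
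\begin{equation}\label{apriori}
|G_N|\lesssim1+\frac1{N|\eta|}\qquad\text{in }\DD_{\delta_0}.
\end{equation}

\subsection{The Density}
Let $\iota_N$ be the indicator of the complement of $\DD_{\delta_0}\cap\{|\eta|<1/N\}$, and set
\begin{equation*}
P_N=2\Cau[\iota_NG_N\db W]-H_N-W^2.
\end{equation*}
By \eqref{apriori} and (C1), inserting $\iota_N$ changes the Cauchy transform by $O(1/N)$. So \eqref{loop} gives
\begin{equation}\label{quad}
(G_N-W)^2+P_N=O\big(1/(N|\eta|)\big)\qquad\text{in }\DD_{\delta_0}\cap\{|\eta|\geq1/N\}.
\end{equation}
By A1 and (C1), $P_N$ converges uniformly in $\DD_{\delta_0}$ to a continuous function $P_\infty$, and $(G_\infty-W)^2=-P_\infty$ off the axis. On $[-\delta_0/2,\delta_0/2]$ the functions $P_N$ are real, and they are bounded in $C^{1,\gamma}$ by \eqref{apriori} and (C2). Here the part of the Cauchy transform coming from outside $\DD_{\delta_0}$ is bounded and holomorphic.

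By A2, $\limsup_{\eta\downarrow0}\im G_\infty(i\eta)<0$. Since $W(0)$ and $P_\infty(0)$ are real, this forces $P_\infty(0)>0$. Choose $\delta_1<\min(\delta_0/2,1)$ so that $\re P_N\geq c>0$ in $\DD_{\delta_1}$ for all large $N\leq\infty$. In that disc define, with the principal square root,
\begin{equation*}
q_N=\sqrt{P_N},\qquad\Gamma_N=W-i\sgn(\eta)q_N,\qquad\rho_N=\tfrac1\pi q_N|_\R.
\end{equation*}
The sign of $\im G_\infty$ shows that $G_\infty=\Gamma_\infty$. Thus $\rho_\infty=\rho$ by Stieltjes inversion, and $\rho_N$ has the stated lower bound, regularity and limit.

The left side of \eqref{quad} is the product of $G_N-W+iq_N$ and $G_N-W-iq_N$, whose difference is bounded below. For large $C$, exactly one factor is small at each point of the connected set $\DD_{\delta_1}\cap\{\eta>C/N\}$. By continuity it is the same factor throughout, and the convergence $G_N\to G_\infty$ identifies it. Using symmetry for $\eta<0$ and \eqref{apriori} for $|\eta|\leq C/N$, we obtain
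\begin{equation}\label{mean}
|G_N-\Gamma_N|\lesssim\frac1{N|\eta|}\qquad\text{in }\DD_{\delta_1}.
\end{equation}
The chain rule gives $\db q_N=(\iota_NG_N-W)\db W/q_N$. Let $\delta_\R$ denote length measure on the real axis. As distributions in $\DD_{\delta_1}$,
\begin{equation}\label{dbar}
\db\Gamma_N=\pi\rho_N\delta_\R+u_N,\qquad u_N=-i\sgn(\eta)\frac{\db W}{q_N}(\iota_NG_N-\Gamma_N),\qquad|u_N|\lesssim\frac{|\eta|^{\gamma-1}}N.
\end{equation}
The last bound follows from \eqref{mean} for $|\eta|\geq1/N$, and from $|\Gamma_N|\lesssim1$ otherwise. We extend $u_N$ by zero outside the disc.

\subsection{Conclusion}
\begin{proof}[Proof of Proposition \ref{local}]
Let $f$ be real and supported in a subinterval of $[-\delta_1/2,\delta_1/2]$ of length $2l$, with $|f^{(j)}|\leq l^{-j}$ for $j\leq2$. Its extension is bounded, is supported in a set of area $O(l^2)$, and satisfies $|\db\tilde f|\lesssim|\eta|/l^2$. Since $\db G_N=\pi\bar\mu_N$, \eqref{mean} and \eqref{dbar} give
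\begin{equation}\label{onescale}
\pi\int f\,(d\bar\mu_N-\rho_Ndx)=-\int\db\tilde f\,(G_N-\Gamma_N)\,d^2z+\int\tilde fu_N\,d^2z=O(1/N).
\end{equation}
Put $\delta=\delta_1/8$. Take a smooth $0\leq\chi_1\leq1$, supported in $[-4\delta,4\delta]$ and equal to $1$ on $[-2\delta,2\delta]$, and set
\begin{equation*}
m_N=N\chi_1\rho_N\,dx+N(1-\chi_1)\bar\mu_N.
\end{equation*}
Then $\E\nu(f)=N\int\chi_1f\,(d\bar\mu_N-\rho_Ndx)$. If $f$ is adapted to $z\in\DD_1$, decompose $\chi_1f$ dyadically around $\re z$. By \eqref{onescale}, the piece at scale $2^k|\eta|$ contributes $O(2^{-k})$. Hence $\E\nu(f)=O(1)$, and Theorem \ref{T1} gives (i).

By \eqref{dbar}, the function $\int\frac{m_N(dy)}{z-y}-N\Gamma_N+N\Cau u_N$ is holomorphic in $\DD_{2\delta}$. It is $O(1/|\eta|)$ by (i), \eqref{mean} and (C1), so it is bounded in $\DD_\delta$ by (C3). Letting $\eta\downarrow0$ and taking real parts gives (ii).
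\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
The function $\xi/(C\|\theta\|_{C^2})$ is adapted to $a+iL$, so $|\E\Fluct_N(\xi)|\lesssim\|\theta\|_{C^2}$. Theorem \ref{T1} and Jensen's inequality give the bound on the Laplace transform.

Assume T. By Theorem \ref{T1}, $N\int f\,d(\bar\mu_N-\mu_V)$ is bounded for each $f\in C_c^\infty$. By the uniform boundedness principle it is $O(\|f\|_{C^k})$, for some $k$, when $f$ is supported in a fixed compact set. Let $\chi_2$ be a cutoff equal to $1$ on the support of $\mu_V$. Taking $f=\chi_2$ shows that $N\int(1-\chi_2)\,d\bar\mu_N=O(1)$. Taking $f=\chi_2/(z-\cdot)$ then gives $N|G_N-G_\infty|\lesssim|\eta|^{-k-1}$ in $\DD_{\delta_1}$. By \eqref{mean}, $N|q_N-q_\infty|$ obeys the same bound. Finally $\db(q_N-q_\infty)=i\sgn(\eta)u_N$ in the disc, so (C1) and (C3) give $N|q_N-q_\infty|\lesssim1$ in $\DD_\delta$.
\end{proof}

\section{Main Comparison}\label{comparison}
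In this section we prove Theorem \ref{T3}. Throughout, $R$ is a large integer and $D=R^{1/100}$.

\subsection{Flattening}
\begin{defi}
A log-gas with weight $w$ is \textit{flat at scale} $R$, with constant $K$, if there is a finite positive measure $m$, equal to Lebesgue measure on $[-6R,6R]$, such that:
\begin{enumerate}
\item[(F1)] $(\log w)'(x)=-\beta\,\pv\int\frac{m(dy)}{x-y}$ on $[-2R,2R]$;
\item[(F2)] $\|\sum_if(x_i)-\int f\,dm\|_p\leq K\sqrt p$ whenever $p\geq1$ and $f$ is adapted to a point of $\DD_{6R}$.
\end{enumerate}
\end{defi}

\begin{lem}\label{flatten}
For $R\leq cN$ there is a random variable $Q$ with $\|e^{\pm Q}-1\|_2\lesssim R/N$ and the following property. Under $\tilde\P=e^Q\P_N/\E e^Q$, the configuration $\Xi_N$ agrees in $[-R,R]$ with a log-gas that is flat at scale $R$, with $K$ independent of $N$ and $R$.
\end{lem}
\begin{proof}
Let $n=N\rho_N(0)$ and $r=12R/n$, which is small. Let $\chi$ be a cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $t\in[0,1]$ set
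\begin{equation*}
v(x)=\chi(x/r)\big(T_N(x)/n-x\big),\qquad\phi_t=\mathrm{id}+tv,\qquad\phi=\phi_1,\qquad v_t=v\circ\phi_t^{-1}.
\end{equation*}
The functions $r^{-2}v(r\,\cdot)$ and $r^{-2}v_t(r\,\cdot)$ are bounded in $C^{2,\gamma}$. Define
\begin{gather*}
g(x)=\chi(x/r)\Big(\beta\int_0^xe_N+\big(1-\tfrac\beta2\big)\log\phi'(x)\Big),\\
Q=\frac\beta2\iint\log\phi[x,y]\,d\nu d\nu+\sum_ig(x_i)-\E\sum_ig(x_i).
\end{gather*}
Since $|g'|\lesssim1$, Theorem \ref{T1} with $z=ir$ bounds the $L^p$ norm of the centered sum by $Cr\sqrt p$. Next, $\log\phi[x,y]=\int_0^1v_t[\phi_t(x),\phi_t(y)]\,dt$, so
\begin{equation*}
\iint\log\phi[x,y]\,d\nu d\nu=-\frac1\pi\int_0^1\!\!\int\db\tilde v_t(z)\,\nu\Big(\frac1{\phi_t-z}\Big)^2d^2z\,dt.
\end{equation*}
Here $|\db\tilde v_t|\lesssim r(|\eta|/r)^{1+\gamma}\indic_{|z|\leq3r}$. Up to a constant factor, $\eta/(\phi_t-z)$ is adapted to $\phi_t^{-1}(\re z)+i\eta$. Proposition \ref{local} now gives $\|Q\|_p\lesssim pr$, and so $\|e^{\pm Q}-1\|_2\lesssim r$.

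Under $\tilde\P$, the points $\phi(x_i)$ form a log-gas whose weight $w$ is given by
\begin{equation*}
\log w(\phi(x))=-\beta NV(x)-\beta\int\log\phi[x,y]\,m_N(dy)-\big(1-\tfrac\beta2\big)\log\phi'(x)+g(x).
\end{equation*}
On $[-r,r]$ the derivative of the right side is $-\beta\phi'(x)\,\pv\int\frac{m_N(dy)}{\phi(x)-\phi(y)}$, and $n\phi=T_N$. Hence the points $n\phi(x_i)$ satisfy (F1), with $m$ the image of $m_N$ under $n\phi$. Composition with $\phi$ preserves adaptedness up to a constant factor, so (F2) follows from Proposition \ref{local} and Cauchy--Schwarz.
\end{proof}

\subsection{Boundary Conditions}
Let $f_*(x)=-\pv\int_{-2R}^{2R}\frac{dy}{x-y}$. On $[-3R/2,3R/2]$ we have $|f_*|\lesssim1$ and $1/R\leq-f_*'\lesssim1/R$.

\begin{defi}
A \textit{boundary condition} consists of an increasing sequence $(y_j)_{R<|j|\leq2R}$ with $|y_j-j|\leq D$, and a smooth function $b$ on $[-3R/2,3R/2]$. Its Gibbs measure $\pi$ is the log-gas $(x_i)_{|i|\leq R}$ with weight
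\begin{equation}\label{weight}
\indic_{y_{-R-1}<x<y_{R+1}}\prod_j|x-y_j|^\beta\exp\Big(\beta\int_0^x(f_*+b)\Big).
\end{equation}
Its \textit{size} is the least $M\geq1$ such that $R|b|+R^2|b'|\leq M$ and
\begin{equation}\label{partial}
\Big|\sum_{j=R+1}^{R+k}(y_{\pm j}\mp j)\Big|\leq MR^{1/4}k^{3/4},\qquad1\leq k\leq R.
\end{equation}
It is \textit{rigid} if $\pi(\max_i|x_i-i|>D)\leq R^{-5-10/\beta}$.
\end{defi}

\begin{lem}\label{typical}
The points of a log-gas that is flat at scale $R$ can be labeled increasingly by consecutive integers so that the following hold, with constants depending only on $K$ and $\beta$.
\begin{enumerate}
\item[(i)] With probability $1-O(1/R)$, $|x_j-j|\leq D$ for all $|j|\leq2R$.
\item[(ii)] For $t\geq1$, with probability $1-O(t^{-2}+1/R)$, the conditional law of $(x_i)_{|i|\leq R}$ given $(x_j)_{|j|>R}$ is the Gibbs measure of a rigid boundary condition of size at most $t$.
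\end{enumerate}
\end{lem}
\begin{proof}
By a \textit{bump of width} $l$ we mean a smooth probability density $\varphi$, supported in a subinterval of $[-5R,5R]$ of length $l$, with $|\varphi|+l|\varphi'|\lesssim1/l$. Fix a bump $\varphi_0$ of width $R$ supported in $[4R,5R]$. For a given labeling let $n(x)$ be the right-continuous counting function with $n(x_j)=j$, and let $h(x)=n(x)-x$. We choose the unique labeling for which $\int\varphi_0h\in[0,1)$.

Suppose that $|x_j-j|\leq D$ for $R<|j|\leq2R$. Moving $(x_i)_{|i|\leq R}$ within $(x_{-R-1},x_{R+1})$ does not change $n$ on $[4R,5R]$, so it does not change the labeling. By (F1), the conditional law is then the Gibbs measure for $y_j=x_j$ and
\begin{equation*}
b(x)=\sum_{|j|>2R}\frac1{x-x_j}-\int_{|y|>2R}\frac{m(dy)}{x-y}.
\end{equation*}

Consider two bumps of width comparable to $l$, at distance $O(l)$ from each other. The primitive of their difference is adapted up to a constant factor. By (F2) and a dyadic telescoping sum ending at $\varphi_0$, any bump of width $l\leq R$ satisfies
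\begin{equation}\label{bump}
\Big\|\int\varphi h\Big\|_p\lesssim_p\log(2R/l).
\end{equation}
Since $n$ is monotone, the case $l=1$ gives $\|\sup_I|h|\|_p\lesssim_p\log R$ for unit intervals $I\subset[-4R,4R]$. So the event $\mathcal R=\{\sup_{[-4R,4R]}|h|\leq D\}$ has probability $1-O_A(R^{-A})$ for every $A$. On $\mathcal R$ we have $|x_j-j|\leq D$ for $|j|\leq7R/2$. This proves (i), and Markov's inequality gives the rigidity in (ii).

It remains to show that the size $M$ satisfies $\|M\indic_{\mathcal R}\|_2\lesssim1$. Let $I\subset[-3R,3R]$ be an interval. Write $\indic_I$ as a sum of terms $O(l)\varphi$, with boundedly many bumps $\varphi$ of each dyadic width $1\leq l\leq\min(|I|,R)$, plus a bounded remainder within distance $O(1)$ of the endpoints. Then \eqref{bump} gives $\|\int_Ih\|_p\lesssim_pR^{1/8}|I|^{7/8}$. By Kolmogorov's continuity criterion, there is $M_1\geq1$ with $\|M_1\|_2\lesssim1$ such that $|\int_Ih|\leq M_1R^{1/4}|I|^{3/4}$ for all such $I$. On $\mathcal R$, for $1\leq k\leq2R$,
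\begin{equation}\label{sums}
\sum_{j=R+1}^{R+k}(x_j-j)=-\int_R^{R+k}(n(x)-\lfloor x\rfloor)\,dx+O(D^2)=O(M_1R^{1/4}k^{3/4}),
\end{equation}
and likewise on the left. This controls \eqref{partial}.

Finally let $|z|=7R/4$. Let $\chi$ be a cutoff at scale $R$, equal to $1$ on $[-2.2R,2.2R]$ and supported in $[-2.8R,2.8R]$. Split $\frac1{z-\cdot}$ into $\frac{1-\chi}{z-\cdot}$ and $\kappa=\frac\chi{z-\cdot}$. By (F2), the first part contributes $O(1/R)$ to $b(z)$ in $L^2$. On $\mathcal R$ the second contributes
\begin{equation*}
\sum_{2R<|j|\leq3R}\kappa'(j)(x_j-j)+O(1/R),
\end{equation*}
which is $O(M_1/R)$ by \eqref{sums} and summation by parts. Cauchy's formula on $|z|=7R/4$ then controls $R|b|+R^2|b'|$ on $[-3R/2,3R/2]$.
\end{proof}

\subsection{Interpolation}
The following is the central estimate.

\begin{prop}\label{main}
Let $\sqrt R\leq\ell\leq R/100$, $\Lambda=\log(R/\ell)$ and $u=(x_i)_{|i|\leq2\ell}$. Let $\pi^0,\pi^1$ be the Gibbs measures of two rigid boundary conditions of size at most $M\leq D$. For a Borel set $B$, put $q(\tau)=\pi^\tau(u\in B)+R^{-1/4}$. Then
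\begin{equation*}
|q(1)-q(0)|+\Big|\log\log\frac6{q(1)}-\log\log\frac6{q(0)}\Big|\lesssim\frac M{\sqrt\Lambda}.
\end{equation*}
\end{prop}

\begin{proof}
Interpolate $y$ and $b$ linearly. This gives boundary conditions of size at most $M$, with Gibbs measures $\pi^\tau$ for $\tau\in[0,1]$. Expectations below refer to $\pi^\tau$, and a dot denotes $\partial_\tau$. We write $(z_j)_{|j|\leq2R}$ for the free points $x_i$ together with the frozen points $y_j$.

\medskip\noindent\textbf{Step 1: rigidity along the path.}
Let $w^\tau$ be the weight \eqref{weight}, and let $w^+=w^0(\cdot-2D)$. Since $y_j^0+2D\geq y_j^\tau$, each endpoint of the support of $w^+$ lies to the right of the corresponding endpoint for $w^\tau$. On the intersection of the supports,
\begin{equation*}
\frac1\beta\Big(\log\frac{w^+}{w^\tau}\Big)'\geq\sum_j\Big(\frac1{x-y_j^0-2D}-\frac1{x-y_j^\tau}\Big)+\frac{2D}R-\frac{2M}R\geq0.
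\end{equation*}
So \eqref{holley} holds, and $\pi^\tau$ is dominated by the translate of $\pi^0$ by $2D$. Symmetrically, it dominates the translate by $-2D$. Hence
\begin{equation}\label{good}
\pi^\tau(\Good^c)\leq2R^{-5-10/\beta},\qquad\Good=\{\max_i|x_i-i|\leq3D\}.
\end{equation}

\medskip\noindent\textbf{Step 2: integration by parts.}
For smooth $\psi$ set
\begin{equation*}
\Dv_\psi=\beta\sum_{i<i'}\psi[x_i,x_{i'}]+\beta\sum_{i,j}\frac{\psi(x_i)}{x_i-y_j}+\sum_i\big(\psi'+\beta(f_*+b)\psi\big)(x_i).
\end{equation*}
The density of $\pi^\tau$ vanishes on the boundary of the simplex and has integrable gradient. So for smooth $F$,
\begin{equation}\label{ibp}
\E[F\Dv_\psi]=-\E\sum_i\psi(x_i)\partial_iF.
\end{equation}
Let $a=y_{-R-1}$ and $\Delta=y_{R+1}-x_R$. For the same reason, \eqref{ibp} holds for $F=\Delta^{-\beta/2}$. Take $\psi(x)=x-a$, for which $\Dv_\psi\leq CR^2-\beta(x_R-a)/\Delta$. We get
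\begin{equation*}
\tfrac\beta2\,\E\big[(x_R-a)\Delta^{-1-\beta/2}\big]\leq CR^2\,\E\Delta^{-\beta/2}.
\end{equation*}
Since $x_R-a\geq R-\Delta$, H\"older's inequality yields $\|1/\Delta\|_{1+\beta/2}\lesssim R$. The same holds at the left wall. Hence $\|\Dv_\psi\|_{1+\beta/2}\lesssim R^4$ whenever $\|\psi\|_{C^1}\leq R$. For such $\psi$, \eqref{good} gives
\begin{equation}\label{bad}
\E[|\Dv_\psi|\indic_{\Good^c}]\lesssim1/R.
\end{equation}

The unnormalized density is absolutely continuous in $\tau$, with logarithmic derivative
\begin{equation*}
S=\beta\sum_i\Big(\sum_j\frac{\dot y_j}{y_j-x_i}+\int_0^{x_i}\dot b\Big).
\end{equation*}
By the wall estimate, $\E|S|$ is bounded in $\tau$. So $q$ is absolutely continuous and $\dot q=\Cov(\indic_{u\in B},S)$.

\medskip\noindent\textbf{Step 3: a barrier.}
Let $d=R^{9/10}$. From now on, with principal branches,
\begin{equation*}
\psi(x)=\psi_0(x)+\psi_0(-x),\qquad\psi_0(x)=R^{1/4}\re(R+x+id)^{-1/4}.
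\end{equation*}
On $\R$ we have $\psi_0(x)\asymp R^{1/4}(d+|R+x|)^{-1/4}$ and $|\psi^{(k)}|\lesssim_k R^{1/40}d^{-k}$. Define
\begin{equation*}
g(x)=\pv\int_{-2R}^{2R}\frac{\psi(y)}{x-y}\,dy,\qquad\bar S=\beta\sum_i\Big(\sum_j\frac{\psi(y_j)}{y_j-x_i}+g(x_i)\Big).
\end{equation*}
We claim that $CM\bar S\pm S$ are increasing for a large constant $C$.

Since $(R+z+id)^{-1/4}$ is holomorphic and decaying in the upper half-plane,
\begin{equation*}
\frac d{dx}\,\pv\int_\R\frac{\psi_0(y)}{x-y}\,dy=-\frac\pi4R^{1/4}\im(R+x+id)^{-5/4}.
\end{equation*}
This is nonnegative for $x\geq-R-d$, where the argument of $R+x+id$ is at most $3\pi/4$. The reflected term is treated symmetrically. So for $|x|\leq R+d$,
\begin{equation*}
g'(x)\geq\int_{|y|>2R}\frac{\psi(y)}{(x-y)^2}\,dy\gtrsim\frac1R\gtrsim\frac{|\dot b(x)|}M.
\end{equation*}
Next, since $D\leq(R/d)^{1/4}$, we have for $1\leq k\leq R$
\begin{equation*}
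\Big|\sum_{j=R+1}^{R+k}\dot y_j\Big|\leq2\min\big(Dk,MR^{1/4}k^{3/4}\big)\lesssim Mk\Big(\frac R{d+k}\Big)^{1/4}\lesssim M\sum_{j=R+1}^{R+k}\psi(y_j).
\end{equation*}
The numbers $(y_j-x_i)^{-2}$ decrease in $j>R$. Summation by parts, here and on the left, gives
\begin{equation*}
\Big|\sum_j\frac{\dot y_j}{(y_j-x_i)^2}\Big|\lesssim M\sum_j\frac{\psi(y_j)}{(y_j-x_i)^2}.
\end{equation*}
Thus $|\partial_iS|\lesssim M\partial_i\bar S$ on the whole simplex, which proves the claim.

Let $\Phi$ and $\bar\Phi$ be the centered conditional expectations of $S$ and $\bar S$ given $u$. We have $|\dot q|\leq\lambda q+\E(|\Phi|-\lambda)_+$ for every $\lambda\geq0$. Applying Lemma \ref{order} and rescaling $\lambda$, we find
\begin{equation}\label{qdot}
|\dot q|\lesssim M\big(\lambda q+\E(|\bar\Phi|-\lambda)_+\big),\qquad\lambda\geq0.
\end{equation}

\medskip\noindent\textbf{Step 4: the barrier is almost a divergence.}
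We have $\psi(x)f_*(x)+g(x)=-\int_{-2R}^{2R}\psi[x,y]\,dy$. So, up to an additive constant, $\Dv_\psi+\bar S$ equals
\begin{equation*}
\frac\beta2\sum_{j,j'}\psi[z_j,z_{j'}]-\beta\sum_i\int_{-2R}^{2R}\psi[x_i,y]\,dy+\sum_i\big((1-\tfrac\beta2)\psi'+\beta\psi b\big)(x_i).
\end{equation*}
This expression is $O(R^3)$ everywhere. Its derivative in $x_i$ is
\begin{equation*}
\beta\Big(\sum_j\partial_1\psi[x_i,z_j]-\int_{-2R}^{2R}\partial_1\psi[x_i,y]\,dy\Big)+(1-\tfrac\beta2)\psi''(x_i)+\beta(\psi b)'(x_i).
\end{equation*}
On $\Good$ the bracket is a Riemann sum error of order $RD\|\psi'''\|_\infty+\|\psi''\|_\infty$, and the whole derivative is $O(R^{-8/5})$. The set $\Good$ is convex, with $\ell^1$ diameter $O(RD)$. So $\Dv_\psi+\bar S$ oscillates by $O(R^{-1/2})$ on $\Good$. Since $\E\Dv_\psi=0$, \eqref{good} gives
\begin{equation}\label{div}
\|\bar S-\E\bar S+\Dv_\psi\|_1\lesssim R^{-1/2}.
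\end{equation}

\medskip\noindent\textbf{Step 5: the logarithmic cutoff.}
Let $\chi$ be smooth and increasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Set
\begin{equation*}
\phi(x)=\psi(x)\,\chi\Big(\frac{\log(R/(2|x|))}{\log(R/(6\ell))}\Big).
\end{equation*}
This function is even, is supported in $[-R/2,R/2]$, and equals $\psi$ on $[-3\ell,3\ell]$. Apply \eqref{ibp} to functions of $u$ supported in $\{\max_i|u_i|<3\ell\}$. It shows that $\E[\Dv_{\psi-\phi}|u]=0$ on this event, which contains $\Good$. With \eqref{bad} and \eqref{div}, we get
\begin{equation}\label{cut}
\big\|\bar\Phi+\E[\Dv_\phi\indic_\Good|u]\big\|_1\lesssim R^{-1/2}.
\end{equation}

Write $\langle x\rangle=\ell+|x|$. On $[-R/2,R/2]$ we have $\psi+R|\psi'|\lesssim1$, and therefore
\begin{equation*}
|\phi(x)|\lesssim\Lambda^{-1}\log(R/\langle x\rangle),\qquad|\phi'(x)|\lesssim(\Lambda\langle x\rangle)^{-1}.
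\end{equation*}
As $\phi$ is even, for $|x|\leq|y|$ we obtain
\begin{equation*}
\Lambda|\phi[x,y]|\lesssim\frac{\log\langle y\rangle-\log\langle x\rangle}{\langle y\rangle-\langle x\rangle}\lesssim\langle x\rangle^{-1/4}\langle y\rangle^{-3/4}.
\end{equation*}
On $\Good$ we have $\langle z_j\rangle\asymp\langle j\rangle$, so
\begin{equation*}
\mathcal E:=\sum_{j,j'}\phi[z_j,z_{j'}]^2+\frac1R\sum_i\phi(x_i)^2\lesssim\frac1{\Lambda^2}\Big(1+\sum_{|j|\leq2R}\frac1{\langle j\rangle}\Big)\lesssim\frac1\Lambda.
\end{equation*}
Take $t=\pm\sqrt\Lambda$, so that $|t\phi'|\leq1/2$. The map $x_i\mapsto x_i+t\phi(x_i)$ preserves the simplex. Changing variables in the partition function, and using $\log(1+s)\geq s-s^2$ for $|s|\leq1/2$ and $|f_*'+b'|\lesssim1/R$, we find
\begin{equation*}
1\geq\E\exp(t\Dv_\phi-Ct^2\mathcal E).
\end{equation*}
Hence $\E[e^{\sqrt\Lambda|\Dv_\phi|}\indic_\Good]\lesssim1$. By \eqref{cut} and Jensen's inequality,
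\begin{equation*}
\E(|\bar\Phi|-\lambda)_+\lesssim\Lambda^{-1/2}e^{-\lambda\sqrt\Lambda}+R^{-1/2}.
\end{equation*}
Take $\lambda=\Lambda^{-1/2}\log(6/q)$ in \eqref{qdot}. Since $R^{-1/4}\leq q\leq2$, this gives
\begin{equation*}
|\dot q|\lesssim M\Lambda^{-1/2}q\log(6/q).
\end{equation*}
Both bounds follow by integration.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}
Take two log-gases that are flat at scale $R$ with a common constant $K$, and sample their boundary conditions independently. On the event of Lemma \ref{typical}(i), all points in $[-\ell,\ell]$ are coordinates of $u$. Averaging Proposition \ref{main} with Lemma \ref{typical}(ii) gives two conclusions.
\begin{enumerate}
\item[(a)] For $\sqrt R\leq\ell\leq R/100$, the laws in $[-\ell,\ell]$ are within $C/\sqrt{\log(R/\ell)}$ in total variation.
\item[(b)] As $R\to\infty$, the laws in $[-R/100,R/100]$ are mutually contiguous.
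\end{enumerate}
For (b), note that if the first gas gives an event vanishing probability, then $q(0)\to0$ in probability. Since the sizes are tight, $q(1)\to0$ in probability as well.

Let the first gas be the flattening of $\P_N$. Let the second be the flattening, at the same scale $R$, of the Gaussian ensemble $V(x)=x^2/4$ with $N'$ particles. By Lemma \ref{flatten} and \cite{VV09}, the second converges in law to $\Sine$ in $(-R,R)$ as $N'\to\infty$. Total variation is lower semicontinuous under convergence in law. So (a) and Lemma \ref{flatten} bound the distance in Theorem \ref{T3} by
\begin{equation*}
CR/N+C/\sqrt{\log(R/\ell)}.
\end{equation*}
Enlarging the window, we may assume $\ell\geq\sqrt N$. The choice $R=\lceil\sqrt{N\ell}\,\rceil$ proves the first assertion.

In particular, the unfolded Gaussian ensemble converges in total variation on each fixed window. For each $R$ we may therefore choose $N'$ so that the second gas is within $1/R$ of $\Sine$ in $[-R,R]$. Now let $R$ be a small multiple of $N$. The measures $\P_N$ and $\tilde\P$ are mutually contiguous, because $e^{\pm Q}$ is bounded in $L^2$. Then (b) gives the second assertion. \qed

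\section{CLT Estimate}\label{clt}
For a configuration $\Xi$, let $X_\ell(\theta)=\sum_{t\in\Xi}\theta(t/\ell)-\ell\int\theta$. We use Lebl\'e's theorem \cite[Theorem 1]{L21}: under $\Sine$, for real $\theta\in C_c^4$, $X_\ell(\theta)$ converges in law to $\mathcal N(0,\frac2\beta\|\theta\|^2_{H^{1/2}})$ as $\ell\to\infty$. We also use the following estimates, proved in Appendix \ref{app}.

\begin{prop}\label{sine}
The following hold under $\Sine$ for large $\ell$.
\begin{enumerate}
\item[(i)] If $\theta\in\Hb$ is supported in $[-2,2]$, then $\|X_\ell(\theta)\|_2\lesssim\|\theta\|_{\Hb}$.
\item[(ii)] Fix a smooth nonzero $\chi\geq0$ supported in $[-\frac12,\frac12]$, and let $\theta_\ell(y)=\chi(y)e^{-2\pi i\ell y}$. Then $\|X_\ell(\theta_\ell)\|_{3/2}\gtrsim\sqrt{\omega_\beta(\ell)}$.
\end{enumerate}
\end{prop}

Let $L$ be small and $\ell=N\rho_N(0)L$. Define $\sigma_N(y)=T_N(Ly)/\ell$ on $[-1,1]$, and extend it affinely to a $C^1$ map of $\R$. Then $\sigma_N'=1+O(L)\in[\frac12,2]$. For $\theta$ supported in $[-1,1]$,
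\begin{equation}\label{unfold}
\Fluct_N(\theta(\cdot/L))=X_\ell(\theta\circ\sigma_N^{-1})\quad\text{evaluated at }\Xi_N.
\end{equation}
By Plancherel's theorem,
\begin{equation*}
\|\theta\|_{\Hb}^2\asymp\int|\theta|^2+\iint_{|x-y|<1}|\theta(x)-\theta(y)|^2\,\frac{\omega_\beta(1/|x-y|)}{|x-y|}\,dxdy.
\end{equation*}
So composition with $\sigma_N^{\pm1}$ is bounded on $\Hb$, uniformly in $N$. Multiplication by a smooth cutoff is bounded too.

\begin{proof}[Proof of Theorem \ref{T4}(i)]
Rescaling $L$, we may assume that $\theta$ is supported in $(-1,1)$. By \eqref{unfold} and Theorem \ref{T3}, it suffices to find the limit of $X_\ell(\theta\circ\sigma_N^{-1})$ under $\Sine$. We have $\theta\circ\sigma_N^{-1}\to\theta$ in $\Hb$. This is clear for smooth $\theta$, and extends by density and uniform boundedness. By Proposition \ref{sine}(i) we may therefore consider $X_\ell(\theta)$ instead. The same proposition lets us approximate $\theta$ by smooth functions, uniformly in $\ell$, and Lebl\'e's theorem concludes. Under T, replacing $\rho_N$ by $\rho$ changes the statistic by $O(L\|\theta\|_{L^1})$.
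\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}(ii)]
Let $\mathcal B$ be the Banach space of continuous complex functions supported in $[-1,1]$ with finite norm $\|\theta\|_\infty+(\int\omega|\hat\theta|^2)^{1/2}$. Let $(x_i')$ be an independent copy of $(x_i)$, and set
\begin{equation*}
Y_N(\theta)=\sum_i\theta(x_i/L)-\sum_i\theta(x_i'/L).
\end{equation*}
Realized on one probability space, these are continuous linear maps from $\mathcal B$ to $L^0$, the space of random variables with convergence in probability. Suppose the assertion is false. Taking real and imaginary parts, we see that $Y_N(\theta)$ is tight, that is, bounded in $L^0$, for each $\theta\in\mathcal B$. By the Banach--Steinhaus theorem \cite[Theorem 2.6]{R91}, the maps $Y_N$ are equicontinuous.

Put $s_\ell=\sqrt{\omega_\beta(\ell)}$ and $\vartheta_N=s_\ell^{-1}\theta_\ell\circ\sigma_N$. Since $\omega_\beta(k)\leq\omega_\beta(\ell)(1+k^2/\ell^2)$, we have $\|\theta_\ell\|_{\Hb}\lesssim s_\ell$. So $\vartheta_N$ is bounded in $\Hb$, and it tends to $0$ uniformly. As $\omega\leq\epsilon\omega_\beta+C_\epsilon$ for each $\epsilon>0$, it tends to $0$ in $\mathcal B$. Hence $Y_N(\vartheta_N)\to0$ in probability.

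On the other hand, under $\Sine$ the variable $X=X_\ell(\theta_\ell)/s_\ell$ is centered, with $\|X\|_2\lesssim1\lesssim\|X\|_{3/2}$. For any $a\in\mathbb C$,
\begin{equation*}
\|X-a\|_{3/2}\geq\max\big(|a|,\|X\|_{3/2}-|a|\big)\gtrsim1+|a|\gtrsim\|X-a\|_2.
\end{equation*}
The Paley--Zygmund inequality gives $\P(|X-a|>c)\geq c$, uniformly in $a$ and $\ell$. By \eqref{unfold} and contiguity,
\begin{equation*}
\liminf_N\,\inf_a\,\P_N\big(|\Fluct_N(\vartheta_N(\cdot/L))-a|>c\big)>0.
\end{equation*}
Conditioning on $(x_i')$, we see that $Y_N(\vartheta_N)$ does not tend to $0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{macro}]
The hypothesis implies T. Write $\nu_N=\sum_i\delta_{x_i}-N\mu_V$. We claim that $\nu_{N_k}(f_k)\to0$ in probability whenever $N_k\to\infty$ and $f_k\to0$ in $\Hb$, with supports in a fixed compact subset of $\mathcal O$. By a partition of unity we may assume that the supports lie in a small fixed interval. The claim then follows from \eqref{unfold}, Proposition \ref{sine}(i), contiguity, and $|\rho_N-\rho|\lesssim1/N$.

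Now let $f_\epsilon$ be mollifications of $f$. The claim shows that $\limsup_N\P_N(|\nu_N(f-f_\epsilon)|>t)\to0$ as $\epsilon\to0$, for every $t>0$. So the Gaussian limits of $\nu_N(f_\epsilon)$ are Cauchy in the L\'evy metric. Their limit is Gaussian, and it is the limit of $\nu_N(f)$.
\end{proof}

\appendix
\section{Estimates for the Limiting Process}\label{app}
We dilate $\Sine$ to have intensity $1/(2\pi)$, and put $\alpha=2/\beta$ and $\varsigma_t=\sqrt{2\alpha/t}$. Let $B=B_1+iB_2$, where $B_1,B_2$ are independent standard Brownian motions. By \cite{KS09}, the equation
\begin{equation*}
d\Psi=x\,dt+\varsigma_t\im\big[(e^{i\Psi}-1)\,dB\big]
\end{equation*}
has a unique solution $\Psi(t;x)$ with $\E\Psi=xt$ and $x\Psi\geq0$, and $\Psi(1;\cdot)$ is nondecreasing. Let $U$ be independent and uniform on $[0,2\pi)$. The points where $\Psi(1;\cdot)+U$ crosses $2\pi\mathbb Z$ form the scaling limit of the circular ensemble \cite{KS09}. This stationary process is $\Sine$ \cite{N14,VV17}.

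\subsection{Proof of Proposition \ref{sine}(i)}
Write $\Psi_t=\Psi(t;1)$ and $a_m(t)=\E e^{im\Psi_t}$. By scaling, $\Psi(1;x)$ has the law of $\Psi_x$ for $x>0$. Since $d\langle\Psi\rangle_t=\frac{4\alpha}t(1-\cos\Psi_t)\,dt$, It\^o's formula gives
\begin{equation}\label{ode}
a_m'=ima_m+\frac{\alpha m^2}t(a_{m+1}+a_{m-1}-2a_m),\qquad a_0=1.
\end{equation}
The diffusion field $\sin(\Psi/2)\partial_\Psi$ has simple zeros, at which the drift equals $1$. By H\"ormander's theorem \cite{H67}, $\Psi_t$ modulo $4\pi$ has a jointly smooth density for $t>0$. So $a_m$ decays faster than any power of $m$, locally uniformly in $t>0$. This justifies the termwise operations below.

On sequences $(b_m)_{m\geq1}$, with the convention $b_0=0$, let
\begin{equation*}
(\mathsf Mb)_m=mb_m,\qquad(\mathsf Lb)_m=\alpha m^2(b_{m+1}+b_{m-1}-2b_m).
\end{equation*}
Set $c_1=(i\alpha,0,0,\dots)$, $c_2=i\mathsf M^{-1}(\mathsf L+1)c_1$ and $b=a-c_1/t-c_2/t^2$. Then
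\begin{equation*}
b'=i\mathsf Mb+t^{-1}\mathsf Lb+t^{-3}(\mathsf L+2)c_2,
\end{equation*}
and the last sequence is finitely supported. Let $\|b\|$ be the $\ell^2$ norm, and define
\begin{align*}
\mathcal L&=\|b\|^2-\frac{10\alpha}t\sum_{m\geq1}\im(b_{m+1}\bar b_m),\\
\mathcal Q&=\sum_{m\geq1}\big(2m^2|b_m|^2-(2m^2+2m-4)\re(b_{m+1}\bar b_m)\big)\\
&=2|b_1|^2+4\sum_{m\geq2}|b_m|^2+\sum_{m\geq2}(m^2+m-2)|b_{m+1}-b_m|^2.
\end{align*}
Differentiating, we find
\begin{equation*}
\mathcal L'=-\frac{2\alpha}t\mathcal Q-\frac{10\alpha}{t^2}\im\sum_{m\geq1}(\mathsf Lb)_m(\bar b_{m-1}-\bar b_{m+1})+O\big(t^{-2}\|b\|^2+t^{-3}\|b\|\big).
\end{equation*}
The sum is $O(\sum_mm^2|b_m-b_{m-1}|^2)=O(\mathcal Q)$. Also $\mathcal Q\geq2\|b\|^2$ and $\mathcal L=(1+O(1/t))\|b\|^2$. For large $t$ we conclude that
\begin{equation*}
\mathcal L'\leq-\Big(\frac{4\alpha}t-\frac C{t^2}\Big)\mathcal L+\frac C{t^3}\sqrt{\mathcal L}.
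\end{equation*}
Gronwall's lemma gives
\begin{equation}\label{decay}
\|a(t)-c_1/t\|\lesssim t^{-\kappa}\quad\text{for }t\geq1,\qquad\kappa=\min(4/\beta,3/2).
\end{equation}

Let $v(x)$ be the variance of the number of points in $(0,x]$. This number has the law of $\lfloor(\Psi_x+U)/(2\pi)\rfloor$. Given $\Psi_x$, it has mean $\Psi_x/(2\pi)$ and variance $\pi^{-2}\sum_{m\geq1}m^{-2}(1-\cos m\Psi_x)$. Hence
\begin{equation*}
\pi^2v(x)=\alpha\int_0^x\frac{1-\re a_1(t)}t\,dt+\sum_{m\geq1}\frac{1-\re a_m(x)}{m^2},\qquad\pi^2v'(x)=\sum_{m\geq1}\frac{\im a_m(x)}m,
\end{equation*}
where the second formula follows from the first and \eqref{ode}. The derivative is bounded, being the expectation of a sawtooth function. By \eqref{decay}, for some constant $c$,
\begin{equation*}
v(|x|)=\frac\alpha{2\pi^2}\log(1+x^2)+c+e(x),\qquad|e(x)|+|e'(x)|\lesssim(1+|x|)^{-\kappa}.
\end{equation*}

Let $\theta$ be real and smooth, and $f=\theta(\cdot/\ell)$. By stationarity,
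\begin{equation*}
\Var\sum_if(x_i)=-\frac12\iint f'(x)f'(y)\,v(|x-y|)\,dxdy.
\end{equation*}
The constant contributes nothing. The logarithm contributes a multiple of $\int|k|e^{-|k|}|\hat f|^2$. We may multiply $e$ by a cutoff at scale $\ell$ that equals $1$ on $[-4\ell,4\ell]$. The product has $W^{1,1}$ norm $O(A_\beta(\ell))$, so its Fourier transform is $O(A_\beta(\ell)/(1+|k|))$. After rescaling,
\begin{equation*}
\Var\sum_if(x_i)\lesssim\int\Big(|k|+A_\beta(\ell)\frac{k^2}{\ell+|k|}\Big)|\hat\theta(k)|^2\,dk\lesssim\int\omega_\beta|\hat\theta|^2.
\end{equation*}
The last step uses that $A_\beta(t)$ increases and $A_\beta(t)/t$ decreases. The bound extends to $\Hb$ by Fatou's lemma, since $\|X_\ell(\theta)\|_1\lesssim\ell\|\theta\|_{L^1}$. \qed

\subsection{Proof of Proposition \ref{sine}(ii)}
In the present normalization, we must bound from below the $L^{3/2}$ norm of the centered statistic $F$ of $f(x)=\chi(x/\ell)e^{-ix}$. Put $t_0=1/\ell$, and for $t\in[t_0,1]$ define
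\begin{equation*}
U_t=U+\int_{t_0}^t\varsigma_s\,dB_2(s),\qquad Z_t=\int_{t_0}^te^{-iU_s}\,dB_s,\qquad J_m(t;x)=e^{im(\Psi(t;x)+U_t)}.
\end{equation*}
Then $Z$ is again a complex Brownian motion. For each $c$, the phase $U_1+c$ is uniform modulo $2\pi$ and independent of $B$. So $F$ has the law of
\begin{equation*}
F_c=-\int f'(x)\Big(\Big\lfloor\frac{\Psi(1;x)+U_1+c}{2\pi}\Big\rfloor-\frac x{2\pi}\Big)dx.
\end{equation*}
The Fourier series of the fractional part gives $\int_0^{2\pi}F_ce^{-ic}\,dc=iY$, where $Y=\int f'(x)J_1(1;x)\,dx$. Thus $\|Y\|_{3/2}\leq2\pi\|F\|_{3/2}$.

Let $E_m(t,s)=e^{imx(t-s)}(s/t)^{\alpha m^2}$. By It\^o's formula and variation of constants,
\begin{equation}\label{duhamel}
J_m(t)=E_m(t,t_0)J_m(t_0)+\frac m2\int_{t_0}^tE_m(t,s)\,\varsigma_s\big(J_{m+1}\,dZ_s-J_{m-1}\,d\bar Z_s\big).
\end{equation}
For a deterministic kernel $k$ on $\{t_0<t_3<t_2<t_1<1\}$, let $I(k)=\iiint k\,d\bar Z_{t_3}d\bar Z_{t_2}dZ_{t_1}$, so that $\|I(k)\|_2^2=8\int|k|^2$. Integrals against $dZ$ and $d\bar Z$ are orthogonal. Applying \eqref{duhamel} successively with $m=1,2,1$, and using $J_0=1$, we get $\E[J_1(1;x)\overline{I(k)}]=8\int k_x\bar k$, where
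\begin{equation*}
k_x=\tfrac14\varsigma_{t_1}\varsigma_{t_2}\varsigma_{t_3}\,t_1^\alpha(t_2/t_1)^{4\alpha}(t_3/t_2)^\alpha\,e^{ix(1+t_1-t_2-t_3)}.
\end{equation*}
Choose $k=\int f'(x)k_x\,dx$. All $L^p$ norms are equivalent on the third Wiener chaos, so
\begin{equation*}
8\int|k|^2=\E[Y\overline{I(k)}]\leq\|Y\|_{3/2}\|I(k)\|_3\lesssim\|Y\|_{3/2}\Big(\int|k|^2\Big)^{1/2}.
\end{equation*}
Restrict to the region $t_1\geq10/\ell$, $0.6\leq t_2/t_1\leq0.7$, $|t_1-t_2-t_3|\leq1/\ell$. There the three times are comparable and $|\int f'(x)e^{ix(1+t_1-t_2-t_3)}dx|\gtrsim\ell$. Hence $|k|^2\gtrsim\ell^2t_1^{2\alpha-3}$, and
\begin{equation*}
\|F\|_{3/2}^2\gtrsim\int|k|^2\gtrsim\ell\int_{10/\ell}^1t^{4/\beta-2}\,dt\gtrsim\ell A_\beta(\ell)=\omega_\beta(\ell).
\end{equation*}
This completes the proof. \qed

\begin{thebibliography}{AGZ10}
\small
\bibitem[AGZ10]{AGZ10} G. Anderson, A. Guionnet, O. Zeitouni, \emph{An introduction to random matrices}, Cambridge Univ. Press, 2010.
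\bibitem[A26a]{A26a} T. Assiotis, \emph{Uniqueness for DLR equations of $\Sine$}, arXiv:2609.06832.
\bibitem[A26b]{A26b} T. Assiotis, \emph{BKT transition for $\Sine$}, arXiv:2610.13484.
\bibitem[BFG15]{BFG15} F. Bekerman, A. Figalli, A. Guionnet, \emph{Transport maps for $\beta$-matrix models and universality}, Comm. Math. Phys. 338 (2015).
\bibitem[BLS18]{BLS18} F. Bekerman, T. Lebl\'e, S. Serfaty, \emph{CLT for fluctuations of $\beta$-ensembles with general potential}, Electron. J. Probab. 23 (2018).
\bibitem[BL18]{BL18} F. Bekerman, A. Lodhia, \emph{Mesoscopic central limit theorem for general $\beta$-ensembles}, Ann. Inst. H. Poincar\'e Probab. Statist. 54 (2018).
\bibitem[BG24]{BG24} G. Borot, A. Guionnet, \emph{Asymptotic expansion of matrix models in the multi-cut regime}, Forum Math. Sigma 12 (2024).
\bibitem[BEY14]{BEY14} P. Bourgade, L. Erd\H{o}s, H.-T. Yau, \emph{Universality of general $\beta$-ensembles}, Duke Math. J. 163 (2014).
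\bibitem[BH26]{BH26} P. Bourgade, J. Huang, \emph{Loop equations characterize random matrix statistics}, arXiv:2607.07617.
\bibitem[BMP22]{BMP22} P. Bourgade, K. Mody, M. Pain, \emph{Optimal local law and central limit theorem for $\beta$-ensembles}, Comm. Math. Phys. 390 (2022).
\bibitem[CL26]{CL26} S. Chabredier, T. Lebl\'e, \emph{DLR variational principle for the one-dimensional log-gas and another proof of existence of Sine-beta}, arXiv:2611.19271.
\bibitem[DLP26]{DLP26} C. Dworaczek Guera, G. Lambert, L. Peilen, \emph{Mesoscopic transition for $\beta$-ensembles at intermediary temperature}, arXiv:2609.25301.
\bibitem[D93]{D93} E. Dyn'kin, \emph{The pseudoanalytic extension}, J. Anal. Math. 60 (1993).
\bibitem[EY15]{EY15} L. Erd\H{o}s, H.-T. Yau, \emph{Gap universality of generalized Wigner and $\beta$-ensembles}, J. Eur. Math. Soc. 17 (2015).
\bibitem[G25]{G25} S. Gorbunov, \emph{Gessel-type expansion for the circular $\beta$-ensemble and central limit theorem for the sine-$\beta$ process for $\beta\le2$}, arXiv:2510.15172.
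\bibitem[H67]{H67} L. H\"ormander, \emph{Hypoelliptic second order differential equations}, Acta Math. 119 (1967).
\bibitem[J98]{J98} K. Johansson, \emph{On fluctuations of eigenvalues of random Hermitian matrices}, Duke Math. J. 91 (1998).
\bibitem[KR80]{KR80} S. Karlin, Y. Rinott, \emph{Classes of orderings of measures and related correlation inequalities I}, J. Multivariate Anal. 10 (1980).
\bibitem[KS09]{KS09} R. Killip, M. Stoiciu, \emph{Eigenvalue statistics for CMV matrices: from Poisson to clock via random matrix ensembles}, Duke Math. J. 146 (2009).
\bibitem[Lam21]{Lam21} G. Lambert, \emph{Mesoscopic central limit theorem for the circular $\beta$-ensembles and applications}, Electron. J. Probab. 26 (2021).
\bibitem[LS22]{LS22} B. Landon, P. Sosoe, \emph{Almost-optimal bulk regularity conditions in the CLT for Wigner matrices}, arXiv:2204.03419.
\bibitem[L21]{L21} T. Lebl\'e, \emph{CLT for fluctuations of linear statistics in the Sine-beta process}, Int. Math. Res. Not. (2021).
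\bibitem[N14]{N14} F. Nakano, \emph{Level statistics for one-dimensional Schr\"odinger operators and Gaussian beta ensemble}, J. Stat. Phys. 156 (2014).
\bibitem[P24]{P24} L. Peilen, \emph{Local laws and a mesoscopic CLT for $\beta$-ensembles}, Comm. Pure Appl. Math. 77 (2024); theorem numbers refer to arXiv:2208.14940.
\bibitem[QV25]{QV25} Y. Qu, B. Valk\'o, \emph{On the pair correlation function of the $\Sine$ process}, arXiv:2509.15446.
\bibitem[R91]{R91} W. Rudin, \emph{Functional analysis}, 2nd ed., McGraw-Hill, 1991.
\bibitem[Sh13]{Sh13} M. Shcherbina, \emph{Fluctuations of linear eigenvalue statistics of $\beta$ matrix models in the multi-cut regime}, J. Stat. Phys. 151 (2013).
\bibitem[Sh14]{Sh14} M. Shcherbina, \emph{Change of variables as a method to study general $\beta$-models: bulk universality}, J. Math. Phys. 55 (2014).
\bibitem[VV09]{VV09} B. Valk\'o, B. Vir\'ag, \emph{Continuum limits of random matrices and the Brownian carousel}, Invent. Math. 177 (2009).
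\bibitem[VV17]{VV17} B. Valk\'o, B. Vir\'ag, \emph{The $\Sine$ operator}, Invent. Math. 209 (2017).
\bibitem[Z26]{Z26} A. Zhang, \emph{Almost-optimal bulk regularity conditions in the CLT for G$\beta$E}, arXiv:2610.24211.
\end{thebibliography}

\end{document}
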